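# No percolation at criticality for the vacant set of random interlacements in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all sufficiently large $d$, the vacant set of random interlacements on $\mathbb Z^d$ has no infinite cluster at the critical level $u_*$. The susceptibility and the critical cluster size have their mean-field exponents, the triangle condition holds, and $u_*=\log(2d)+o(1)$. The proof uses no lace expansion. It combines a BK inequality weighted by capacity, a Young inequality that gains powers of $d$, and a multiscale argument showing that vacant paths rarely interact with themselves.

## 1. Introduction

Random interlacements at level $u$ on $\mathbb Z^d$, $d\ge3$, form a Poisson process of doubly infinite random walk trajectories with intensity $u\nu$ [Sz1]. The vacant set $\mathcal V$ consists of the vertices that no trajectory visits. It satisfies $\mathbb P_u(W\subset\mathcal V)=e^{-u\,\mathrm{cap}(W)}$ for finite $W$.

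Let $\mathcal C$ be the cluster of the origin in $\mathcal V$. Let $B_n(z)$ be the set of vertices joined to $z$ by a path in $\mathcal V$ with at most $n$ steps. Put
$$\theta(u)=\mathbb P_u(|\mathcal C|=\infty),\quad \chi(u)=\mathbb E_u|\mathcal C|,\quad \tau_u(x)=\mathbb P_u(x\in\mathcal C),\quad b_n(u)=\mathbb E_u|B_n(0)|.$$

**Previous results.** The threshold $u_*=\inf\{u:\theta(u)=0\}$ is positive and finite [Sz1, SS], and $u_*\sim\log d$ as $d\to\infty$ [Sz2]. The function $\theta$ is continuous on $[0,u_*)$ [T]. Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira [DGRST, Theorem 1.2] proved that the radius of $\mathcal C$ has a stretched exponential tail for every $u>u_*$. In particular,
$$\chi(u)<\infty\qquad\text{for all }u>u_*.\tag{1}$$
Goswami, Rodriguez and Shulzhenko [GRS] proved strong local uniqueness for every $u<u_*$. They deduced that $\theta$ is $C^1$ on $[0,u_*)$ and obtained sharp bounds on the truncated two-point function for $u\ne u_*$.

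These results describe the two phases but not the transition itself. To my knowledge, whether $\theta(u_*)=0$ was open in every dimension, and no critical exponent was known on $\mathbb Z^d$.

For Bernoulli percolation, mean-field behaviour in high dimensions is due to Hara and Slade [HS], through the triangle condition of [AN, BA]. See [DMPS] for a recent alternative approach. Continuity in all dimensions was obtained in 2026 from the Kozma–Nitzan inequality [KNi]; see [BR] for an exposition. These proofs use the BK inequality, or the fact that outside an explored cluster one sees the same model on a smaller graph. Both fail for $\mathcal V$, whose correlations decay like $|x|^{2-d}$ and are not summable in any dimension.

**Theorem 1.** *There is $d_0$ such that the following hold for every $d\ge d_0$, with constants depending only on $d$.*

- (a) *$\theta(u_*)=0$. More precisely, $\theta(u)\le C_d(u_*-u)$ for all $u\le u_*$.*
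- (b) *$\chi(u)\asymp(u-u_*)^{-1}$ as $u\downarrow u_*$.*
- (c) *$\mathbb P_{u_*}(|\mathcal C|\ge n)\asymp n^{-1/2}$ and $b_n(u_*)\asymp n$ for $n\ge1$.*
- (d) *$\sum_{x,y}\tau_{u_*}(x)\tau_{u_*}(y-x)\tau_{u_*}(y)<\infty$.*

*Moreover, $u_*=\log(2d)+o(1)$ as $d\to\infty$.*

Thus $\theta$ is continuous on $[0,\infty)$. By local convergence [W], it also follows that simple random walk on $(\mathbb Z/N\mathbb Z)^d$, run for the critical time $u_*N^d$, leaves a largest vacant component of size $o(N^d)$ in probability.

The value of $d_0$ is very large, and dimensions $3\le d<d_0$ remain open. I do not prove a matching lower bound in (a).

**Method.** Let $A(u)=\sup_{n\ge1} b_n(u)/n$. For a suitable absolute constant $a$ and $u>u_*$, we show that $A(u)\le d^a$ implies $A(u)\le d^{a-1}$. Continuity in $u$ then bounds $A(u_*)$, as in the bootstrap of [HS]. The improvement comes from a supermultiplicative inequality in the spirit of [AN, KNa] (Section 6). The main new step is to deduce from the volume bound alone that long vacant paths spread out and seldom return near themselves (Sections 3 and 4). Apart from (1), we use only standard facts about interlacements, random walks and Poisson processes.

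## 2. Preliminaries

Fix $s=2^{200}$ and $a=2s+6$. The letters $c,C$ denote positive absolute constants. We choose an integer $K$ large compared with these constants, and then take $d$ large. In particular, no $C$ depends on $K$. Constants $c_d,C_d$ may depend on $d$ but not on $u$ or $n$. Throughout,
$$u_0:=0.95\log d\ \le\ u\ \le\ u_1:=2\log d.$$
For $N\le\infty$, we write $H(N)$ for the hypothesis that $b_n\le d^an$ for all integers $1\le n\le N$.

Paths are finite, self-avoiding and nearest-neighbour. Their length is their number of steps, which may be zero. A set or path is *vacant* if it lies in $\mathcal V$. Monotonicity of events refers to $\mathcal V$.

### Random walk estimates

Let $D$ be the uniform distribution on the $2d$ unit vectors, and let $g=\sum_{k\ge0}D^{*k}$. The steps of a closed walk can be matched in opposite pairs, so $D^{*2k}(0)\le(2k-1)!!\,(2d)^{-k}$. By Jensen's inequality, $\|g\|_2^2=\int(1-\hat D)^{-2}$ is at most its value in dimension five. Hence
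$$\|D^{*k}\|_\infty\le\|D^{*k}\|_2\le(k/d)^{k/2},\qquad \|g\|_2\le C,\qquad \|D^{*k}*g\|_\infty\le C(k/d)^{k/2}.\tag{2}$$
Taking $k=2$ gives $g(0)=1+O(1/d)$ and $g(x)\le C/d$ for $x\ne0$. Define
$$p=e^{-u/g(0)},\qquad v=2ug,\qquad \Lambda_n=\{x:v(x)>n^{-3}\},\qquad J(W,W')=\sum_{x\in W,\,y\in W'}v(x-y).$$
Then $0\in\Lambda_n=-\Lambda_n$, and
$$p\ge d^{-2},\qquad 2dp\le d^{1/10},\qquad v(x)\le d^{-0.9}\ \ (x\ne0),\qquad |\Lambda_n|\le Cn^6\log^2d.\tag{3}$$

Since $\mathrm{cap}\{x,y\}=2/(g(0)+g(x-y))$, the trajectories visiting both $x$ and $y$ have $u\nu$-measure at most $v(x-y)$. So those visiting both $W$ and $W'$ have measure at most $J(W,W')$. The Bonferroni inequalities for $\nu$ give
$$p^{|W|}\le\mathbb P(W\text{ vacant})\le e\,p^{|W|}\qquad\text{if }|W|\le d^{0.4}.\tag{4}$$

### Correlation inequalities

**Lemma 2 (weighted BK inequality).** *Let $\mathcal R$ be a family of pairs $(W,W')$ of finite sets with $J(W,W')\le\kappa$. Let $E$ be the event that the first set of some pair is vacant, and $E'$ the event that the second set of some pair is vacant. Then*
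$$\mathbb P\big(W\cup W'\text{ is vacant for some }(W,W')\in\mathcal R\big)\le e^\kappa\,\mathbb P(E)\mathbb P(E').$$

*Proof.* We adapt the splitting argument of [BK]. We may assume that $\mathcal R$ is finite. Let $V$ be the union of its sets. For nonempty $Q\subset V$, let $\xi_Q$ indicate that no trajectory has trace exactly $Q$ on $V$. These variables are independent, with means $p_Q>0$. Let $\xi'$ be an independent copy.

For a collection $\mathcal S$ of such sets, put $\xi^{\mathcal S}_Q=\xi'_Q$ if $Q\in\mathcal S$, and $\xi^{\mathcal S}_Q=\xi_Q$ otherwise. Define
$$F_{\mathcal S}=\max_{(W,W')\in\mathcal R}\ \prod_{Q\text{ meets }W}\xi_Q\prod_{Q\text{ meets }W'}\xi^{\mathcal S}_Q\prod_{Q\in\mathcal S\text{ meets both}}p_Q^{-1}.$$
Then $\mathbb EF_\emptyset$ is the left side of the lemma. When $\mathcal S$ contains every $Q$, $\mathbb EF_{\mathcal S}$ is at most the right side. It suffices to show that adding one set $Q$ to $\mathcal S$ does not decrease the mean.

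Fix all other variables and omit the factors indexed by $Q$. Let $f_0,f_1,f_2,f_3$ be the maxima over pairs for which $Q$ meets neither set, only $W$, only $W'$, or both (with $\max\emptyset=0$). The old conditional mean is $(1-p_Q)f_0+p_Q\max_if_i$. The new one is
$$\mathbb E\max\big(f_0,\ \xi_Qf_1,\ \xi'_Qf_2,\ \xi_Q\xi'_Qf_3/p_Q\big).$$
This is at least $(1-p_Q)f_0+p_Qf_i$ for each $i$. ∎

Suppose an event says that some member of a given family of finite sets is vacant. We call these sets its *witnesses*. Write $\mathbb P^W=\mathbb P(\,\cdot\mid W\text{ vacant})$. Lemma 2 gives
$$\mathbb P^W(E)\le e\,\mathbb P(E)\qquad\text{if }J(W,W')\le1\text{ for every witness }W'\text{ of }E.\tag{5}$$
Under $\mathbb P^W$, the trajectories form the Poisson process restricted to those avoiding $W$. If $X\ge0$ is increasing and $F$ is a decreasing event, the Harris–FKG inequality for Poisson processes [LP] therefore gives
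$$\mathbb E[X;\,W\text{ vacant},\,F]\le\mathbb P(W\text{ vacant},\,F)\,\mathbb E^WX.\tag{6}$$

Put
$$M(n,w)=\sup\{\mathbb E^W|B_n(z)|:\ z\in\mathbb Z^d,\ |W|\le w\}.$$
Let $E$ have witnesses of size at most $w$. Enumerate them, and split $E$ according to the first vacant one. The failure of all earlier witnesses is a decreasing event, so (6) yields
$$\mathbb E^W\big[|B_n(z)|;E\big]\le M(n,|W|+w)\,\mathbb P^W(E).\tag{7}$$

This can be iterated. Let $Y$ count the sequences $(y_1,\dots,y_k)$ with $y_i\in\bigcup_{z\in Z_i}B_n(z)$, where $Z_i$ is a set of at most $m$ points determined by $y_1,\dots,y_{i-1}$. Then
$$\mathbb E[Y;E]\le\big(m\,M(n,w+k(n+1))\big)^k\,\mathbb P(E).\tag{8}$$
The sure event is allowed here, with $w=0$. If $E+y$ denotes the translate of $E$, translation invariance also gives the re-rooting bound
$$\mathbb P\big(E+y\text{ occurs for some }y\in B_n(0)\big)\le\mathbb E\big[|B_n(0)|;E\big].\tag{9}$$

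**Lemma 3.** *If $n>d^{1/10}$ and $H(n)$ holds, then $M(n,n^2)\le n^C$.*

*Proof.* Let $|W|\le n^2$ and $U=\{z\}\cup(W+\Lambda_{2n})$. Each point of $B_n(z)\setminus U$ is reached from a neighbour of $U$ by a vacant path $\gamma$ of length at most $n$ that avoids $U$. Such a path has $J(W,\gamma)\le1$. By (5),
$$\mathbb E^W|B_n(z)|\le|U|(1+2de\,b_n)\le n^C.\qquad∎$$

## 3. A Young inequality with a gain

Young's inequality on $\mathbb Z^d$ gives $\|f*f\|_2\le\|f\|_{4/3}^2$. Inserting random walk steps improves it, uniformly in $f$. The proof combines stability of the inequality on $\mathbb Z$ (compare [CC]) with Beckner's tensorization [Be].

**Lemma 4.** *For every $m\ge1$ there is $C_m$, independent of $d$, such that every finitely supported $f$ on $\mathbb Z^d$ satisfies*
$$\|f*D^{*m}*f\|_2\le C_md^{-m/2}\|f\|_{4/3}^2\le C_md^{-m/2}\|f\|_1\|f\|_2.$$

*Proof.* The second inequality is Hölder's. For the first, we begin by showing that for $f:\mathbb Z\to\mathbb C$ and $|\lambda|\le1$,
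$$\int_{-\pi}^{\pi}|\hat f(k)|^4e^{\lambda\cos k}\,\frac{dk}{2\pi}\le(1+C\lambda^2)\|f\|_{4/3}^4.\tag{10}$$
Normalize so that $\mu=|f|^{4/3}$ is a probability measure, and put $\delta=1-\max\mu$. Since $e^{\lambda\cos k}\le1+\lambda\cos k+\lambda^2$, the left side is at most $(1+\lambda^2)Q_0+|\lambda|Q_1$, where
$$Q_j=\sum_{x+y=z+w+j}|f(x)f(y)f(z)f(w)|.$$

The four-linear form defining $Q_1$ has norm at most one on $\ell^{4/3}$. It vanishes if all four arguments are supported at the same point. Replacing the arguments one at a time by the largest atom of $|f|$ gives $Q_1\le4\delta^{3/4}$.

On $\{x+y=z+w\}$, any three coordinates determine the fourth. Making three of them independent with law $\mu$ gives four probability measures, and the summand of $Q_0$ is their geometric mean. Let $\mu_1$ be the measure obtained from $(x,y,z)$, and $\mu_2$ the one obtained from $(x,z,w)$. Cauchy–Schwarz gives $Q_0^2\le\sum\sqrt{\mu_1\mu_2}$.

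Consider the event
$$E=\{(x-z)(y-z)>0\}=\{x\text{ lies strictly between }z\text{ and }w\}.$$
Let $q_j$ be the probability that three independent samples from $\mu$ take exactly $j$ values. Then $\mu_1(E)=(2q_3+q_2)/3$ and $\mu_2(E)=q_3/3$. So $\mu_2(E)\le\mu_1(E)/2$ and $\mu_1(E)\ge\delta/3$. It follows that
$$1-Q_0^2\ge\tfrac12\sum(\sqrt{\mu_1}-\sqrt{\mu_2})^2\ge\tfrac12\big(\sqrt{\mu_1(E)}-\sqrt{\mu_2(E)}\big)^2\ge c\delta.$$
The left side of (10) is thus at most $1+\lambda^2-c\delta+4|\lambda|\delta^{1/2}\le1+C\lambda^2$.

Since $4/3\le4$, Minkowski's integral inequality lets us apply (10) in each coordinate in turn. With $\lambda=\pm d^{-1/2}$, this gives for $f$ on $\mathbb Z^d$
$$\int|\hat f|^4\cosh(\sqrt d\,\hat D)\le(1+C/d)^d\,\|f\|_{4/3}^4.$$
Now use $x^{2m}\le(2m)!\cosh x$ and Plancherel's identity. ∎

## 4. Vacant paths rarely return

Let $\gamma=(\gamma_0,\dots,\gamma_n)$ be a path. A *loop* of $\gamma$ is a pair $i<k$ with $v(\gamma_k-\gamma_i)>(k-i)^{-3}$. By (3), its length $k-i$ exceeds $d^{0.3}$. Step $j$, from $\gamma_{j-1}$ to $\gamma_j$, is *bad* if $i<j\le k$ for some loop, and *good* otherwise. At a good step,
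$$J(\gamma[0,j-1],\gamma[j,n])\le\sum_{r\ge1}r\cdot r^{-3}<2.\tag{11}$$

A path of length $n\ge1$ is *irregular* if it has more than $\rho_nn$ bad steps, where $\rho_n=\frac1{100}(1-n^{-1/10})$. For a subpath, these notions refer to its own loops. Let $\eta(n)$ be the probability that a vacant irregular path of length $n$ starts at $0$.

Put $R=121$. A *circuit of size $n$* is a cyclic sequence of at most $R$ disjoint paths, called *strands*. The first has length $n$, and the others have length at most $n$. Its *root* is the start of the first strand. Its *jumps* are the vectors from the end of each strand to the start of the next.

Let $\alpha(n)$ be the supremum, over all sequences of jumps, of the probability that there is a vacant circuit of size $n$ rooted at $0$ with those jumps. Circuits with one strand show that
$$t_n(x):=\mathbb P(\text{a vacant path of length }n\text{ joins }0\text{ to }x)\le\alpha(n).\tag{12}$$

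**Proposition 5.** *If $H(N)$ holds, then $\alpha(n)\le n^{-8K}$ and $\eta(n)\le n^{-K}$ for all $1\le n\le N$.*

*Proof.* Suppose first that $n\le d^{1/10}$. There are no loops, so $\eta(n)=0$. For given jumps and given strand lengths with sum $i$, there are at most $(2d)^i\|D^{*i}\|_\infty$ circuits rooted at $0$. By (2)–(4),
$$\alpha(n)\le e(n+1)^R\max_{n\le i\le Rn}\big(d^{1/10}\sqrt{i/d}\big)^i\le e(n+1)^Rd^{-n/4}\le n^{-8K}.$$

Now let $n>d^{1/10}$ and assume both bounds at smaller lengths. Put
$$\ell=\lfloor n^{1/40}\rfloor,\qquad L=\lfloor n^{1/20}\rfloor,\qquad M=M(n,n^2)\le n^C.$$
Call a path *clean* if it has no irregular subpath of length at least $\sqrt\ell$. Subpaths of clean paths are clean.

### Step 1: clean paths spread out

We show that, for every $x$,
$$\mathbb P(\text{a vacant clean path with length in }[\ell,3\ell]\text{ joins }0\text{ to }x)\le n^{-10K}.\tag{13}$$
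Let $G_i(x)$ be the corresponding probability for lengths in $[2^i,2^{i+1})$. Put $m=3a+10$, and suppose that $\sqrt\ell\le2^i\le3\ell$.

A clean path $\gamma$ of length $k\in[2^i,2^{i+1})$ has at most $k/100$ bad steps. So there are at least $k/4$ indices $j\in[k/4,3k/4-m]$ for which steps $j+1$ and $j+m$ are both good. Each such index splits $\gamma$ into the clean path $\gamma[0,j]$, a middle part with $m-1$ vertices, and the clean path $\gamma[j+m,k]$. Different indices give different points $\gamma_j$.

Sum over $(\gamma_j,\dots,\gamma_{j+m})$, and apply (11), Lemma 2 twice, and (4). With $F=G_{i-2}+G_{i-1}+G_i$, this gives the pointwise bound
$$2^{i-2}G_i\le e^5p^{m-1}(2d)^m\,F*D^{*m}*F.$$
By $H(n)$, $\|F\|_1\le6d^a2^i$. Lemma 4 and (3) yield
$$\|G_i\|_2\le Cd^{\,a+1+m/10-m/2}\|F\|_2\le\frac1{3d}\|F\|_2.$$
Hence $\|G_i\|_2\le d^{-1}\max(\|G_{i-1}\|_2,\|G_{i-2}\|_2)$.

At most three values of $i$ contribute to (13). From each of them we can iterate this bound at least $\frac1{200}\log_2n$ times, and finish with $\|G_j\|_2\le b_n$. The probability in (13) is therefore at most $3d^an^{1-(\log_2d)/200}\le n^{-10K}$.

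### Step 2: circuits containing an isolated clean path

Fix a sequence of jumps, and consider circuits $\Gamma$ of size $n$ rooted at $0$ with these jumps. Call $\Gamma$ *tame* if the interior of some strand contains a clean subpath $\pi$, with length in $[\ell,3\ell]$, such that $J(\pi,\Gamma\setminus\pi)\le5$.

Fix the index of that strand and the endpoints $x,y$ of $\pi$. Apply Lemma 2 to the pairs $(\Gamma\setminus\pi,\pi)$. The second factor is bounded by (13).

For the first factor, note that $\Gamma\setminus\pi$ consists of at most $R+1$ paths. Following them forwards from the root with the prescribed jumps, we reach a neighbour of $x$. Following them backwards, we reach a neighbour of $y$. By (8), the sum of the first factor over $x,y$ is at most $(2d)^2M^{R+1}$. Thus
$$\mathbb P(\text{there is a vacant tame circuit})\le n^{C-10K}.\tag{14}$$

### Step 3: the other circuits contain many local defects

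For a set $W$ with $|W|\le L^{1.1}$, put
$$U=\{0\}\cup(W+\Lambda_L),\qquad \Lambda'=\Lambda_n\cup\{\text{unit vectors}\},\qquad S=U-U+\Lambda'+\Lambda'.$$
Then $|U|\le L^8$ and $|S|\le n^C$. The set $S$ is symmetric and contains $U+\Lambda'$.

A *chain* is a sequence of at most $R$ paths of length at most $L$, where the first starts in $S$ and the jumps between consecutive paths lie in $S$. A *$W$-defect* is a set disjoint from $U$ that is the union of a chain ending at some point $y$ and one of the following:

- an irregular path starting at $y$, with length in $[\sqrt\ell,L]$;
- a circuit rooted at $y$, with size in $[\ell,L]$ and all jumps in $S$.

The chain may overlap this path or circuit. A defect has at most $2R(L+1)$ vertices.

Let $E$ be the event that such a path or circuit is vacant with $y=0$. By induction,
$$\mathbb P(E)\le L\ell^{-K/2}+R|S|^RL\ell^{-8K}\le n^{C-K/100}.$$
Sum over $y$, translate $y$ to the origin, reverse the chain, and use (8). For $K$ large, this gives
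$$\mathbb P(\text{some }W\text{-defect is vacant})\le R|S|(|S|M)^R\,\mathbb P(E)\le n^{-2}.\tag{15}$$

**Claim.** *If some vacant circuit $\Gamma$ of size $n$ rooted at $0$ is not tame, then every $W$ with $|W|\le L^{1.1}$ has a vacant $W$-defect.*

Suppose that $W$ has none. Delete the vertices of $U$ from the strands of $\Gamma$. Cut each remaining subpath, from its beginning, into *pieces* with exactly $L$ vertices and at most one shorter *remainder*. At most $R$ remainders finish at the end of a strand, and all the others finish next to $U$. The first strand starts in $U$ and $|U|\le n^{2/5}$, so some piece starts next to $U$.

We grow a tree of distinct pieces from this piece, for 60 generations. Each piece in the tree has an *entry vertex*. For the root, this is its first vertex. For any other piece, it differs from a vertex of the parent piece by an element of $\Lambda_n$. Every vertex of every piece in the tree is therefore the end of a vacant chain avoiding $U$, with at most 61 paths. Since there is no defect, all pieces in the tree are clean.

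To find the children of a piece $P$, choose at least $n^{1/40}/6$ disjoint subpaths of $P$ of length $5\ell$ that avoid its entry vertex. Call them *blocks*. A block has at most $\ell/20$ bad steps, so it has a good step in its second fifth and another in its fourth fifth. The subpath $\pi$ between these steps is clean and has length in $[\ell,3\ell]$. By (11), $J(\pi,\text{block}\setminus\pi)<4$.

As $\Gamma$ is not tame, $J(\pi,\Gamma\setminus\text{block})>1$. This sum has fewer than $n^3$ terms. So we can choose a *source* $x\in\pi$ and a *target* $x'\in\Gamma\setminus\text{block}$ with $x'-x\in\Lambda_n$. Along $P$, the source is at distance at least $\ell$ from every vertex outside its block.

Treat the blocks in turn. Whenever a target lies in a piece not yet in the tree, add that piece as a child of $P$, with the target as its entry vertex. Each of the following situations would produce a circuit.

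1. *A target lies in $P$.* The subpath from source to target is a circuit with one strand.
2. *A target lies in another piece already in the tree.* The new jump closes a cycle of at most 121 pieces in the tree. In each piece, take the subpath between the two jump endpoints. In $P$, these are the source and either the entry vertex or an earlier source.
3. *Two targets from $P$ lie in the same remainder.* Join the two sources in $P$, and join the two targets in the remainder.
4. *Case 3 does not occur, and two targets from $P$ each lie in $U$ or in a remainder finishing next to $U$.* Join the two sources in $P$. For each target in a remainder, add the subpath from that target to the end of the remainder. The two free ends lie in $U+\Lambda'$, so one jump in $S$ closes the circuit.

In each case the circuit is vacant, avoids $U$, and has jumps in $S$. Its strands have length at most $L$, and its strand in $P$ has length at least $\ell$. Root it at the start of a longest strand. That point is reached by a vacant chain avoiding $U$ with at most 62 paths, so we would have a defect.

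Hence none of the four situations occurs, and all but $R+1$ of the targets lie in new pieces. Every piece before generation 60 thus has at least $n^{1/50}$ children. This gives at least $n^{6/5}$ distinct pieces, although $\Gamma$ has at most $R(n+1)$ vertices. The contradiction proves the claim.

Now set $W_0=\emptyset$. As long as a vacant $W_i$-defect exists, let $W_{i+1}$ be the union of $W_i$ and the first such defect in a fixed enumeration. During the first $9K$ steps, $|W_i|\le L^{1.1}$.

Any given history up to step $i$ is the intersection of $\{W_i\text{ vacant}\}$ with a decreasing event. Every $W_i$-defect $W'$ avoids $W_i+\Lambda_L$, so $J(W_i,W')\le1$. By (6), (5) and (15), each step succeeds with conditional probability at most $1/n$.

By the claim, a vacant circuit that is not tame forces all $9K$ steps to succeed. Together with (14), this gives
$$\alpha(n)\le n^{C-10K}+n^{-9K}\le n^{-8K}.$$

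### Step 4: irregular paths

Let $\gamma$ be a vacant irregular path of length $n$ from $0$. Suppose first that $\gamma_k-\gamma_i\in\Lambda_n$ for some $k-i\ge n^{1/4}$. By (9), (7) and (12), such a path exists with probability at most
$$M|\Lambda_n|\sum_{n^{1/4}\le j\le n}\alpha(j)\le n^{C-2K}.$$

Otherwise, every loop of $\gamma$ has length less than $n^{1/4}$. Divide the steps of $\gamma$ into windows of length $r=\lfloor n^{3/4}\rfloor$ and one shorter final window. A bad step of $\gamma$ is bad in its own window unless it lies within $n^{1/4}$ of a window's end. If at most two full windows were irregular, $\gamma$ would have at most $\rho_rn+4n^{3/4}<\rho_nn$ bad steps. So at least three full windows are irregular.

Let $i$ be the end of the first irregular window, and let $k$ be the last index with $\gamma_k\in\gamma[0,i]+\Lambda_n$. Then $k<i+n^{1/4}$, so $\gamma[k+1,n]$ contains the third irregular window. Also $J(\gamma[0,i],\gamma[k+1,n])\le1$.

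Let $E'$ be the event that a vacant irregular path of length $r$ starts in $B_n(0)$. By (9) and (7), $\mathbb P(E')\le M\eta(r)$. Sum over a point $y\in\gamma[0,i]$ with $\gamma_k\in y+\Lambda_n$, and over $\gamma_{k+1}$. Lemma 2 and (7) bound the probability of this second case by
$$2de\,|\Lambda_n|\;\mathbb E\big[|B_n(0)|;E'\big]\,\mathbb P(E')\le n^C\eta(r)^2\le n^{C-1.4K}.$$
Adding the two cases gives $\eta(n)\le n^{-K}$ and completes the induction. ∎

Under $H(\infty)$, interpolation between $\|t_n\|_\infty\le n^{-8K}$ and $\|t_n\|_1\le b_n$ gives
$$\|t_n\|_{4/3}\le d^an^{1-2K}\qquad(n\ge1).\tag{16}$$

## 5. Three consequences

The first consequence removes the polynomial loss in $n$ from Lemma 3.

**Lemma 6.** *Under $H(\infty)$, $M(n,w)\le2(dw)^9(1+b_n)$ for all $w\ge1$ and $n\le\infty$.*

*Proof.* By monotone convergence we may take $n<\infty$. Then
$$\Theta=\sup_{w\ge1}\frac{M(n,w)}{(dw)^9(1+b_n)}$$
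is finite. Fix $z$ and $W$ with $|W|\le w$. Put $q=dw$ and $U=\{z\}\cup(W+\Lambda_q)$. By (3), $|\Lambda_l|\le l^7$ for $l\ge d$.

Each point of $B_n(z)\setminus U$ is reached from a neighbour of $U$ by a vacant path $\gamma$ of length at most $n$ that avoids $U$. Suppose that $\gamma_l\notin W+\Lambda_l$ for all $l>q$. Then
$$J(W,\gamma)\le w\Big((q+1)q^{-3}+\sum_{l>q}l^{-3}\Big)\le1.$$
By (5), the endpoints of such paths and the points of $U$ together contribute at most $q^9(1+b_n)$ to $\mathbb E^W|B_n(z)|$.

Otherwise, take the first $l>q$ with $\gamma_l\in W+\Lambda_l$. Then the following event $E_l$ occurs: a vacant path $\gamma'$ of length $l-1$, with $J(W,\gamma')\le1$, joins a neighbour of $U$ to a neighbour of $W+\Lambda_l$. By (5) and (12), $\mathbb P^W(E_l)\le l^{17}\alpha(l-1)$. Using (7), we obtain
$$M(n,w)\le q^9(1+b_n)+\sum_{l>q}l^{17}\alpha(l-1)M(n,2l).$$
Consequently
$$\Theta\le1+2^9\Theta\sum_{l>d}l^{35}\alpha(l-1)\le1+\Theta/2.\qquad∎$$

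**Lemma 7 (finite-size criterion).** *Let $N>d^{1/10}$ be an integer. If $H(N)$ holds and $b_N\le N/(400d)$, then $b_n\le n$ for all $n\ge N$, and $\chi<\infty$.*

*Proof.* Put $\phi_n=60d\,b_n/n$. Then $\phi_n\le1/4$ for $2N/3\le n\le N$. We extend this bound to $n>N$ by induction. Since $b_n\le(2d+1)b_{n-1}\le n$, the hypothesis $H(n)$ holds.

Let $n'=\lceil2n/3\rceil$, and consider a geodesic from $0$ to a point of $B_n(0)\setminus B_{n'}(0)$. By Proposition 5, Lemma 3 and (7), the expected number of such points with an irregular geodesic is at most $n^{-20}$. Any other such geodesic has at least $n/4$ good steps that split it into two parts of length at most $n'$. Summing over these steps and using Lemma 2 gives
$$b_n\le b_{n'}+\frac{8e^2d}{n}b_{n'}^2+n^{-20}\le(1+\phi_{n'})b_{n'}+n^{-20}.\tag{17}$$
As $n'\le0.7n$, we get $\phi_n\le\frac78\phi_{n'}+60dn^{-21}\le\frac14$, which closes the induction.

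The same recursion shows that $\phi_n$ decays as a power of $n$. Iterating (17) then shows that $b_n$ is bounded. ∎

**Lemma 8.** *Under $H(\infty)$, $\mathbb E|B_n(0)|^2\le C_d(1+b_n)^3$.*

*Proof.* Translate a branching point to the origin, as in the tree-graph inequality of [AN]. It suffices to bound the expected number of triples of endpoints of three vacant paths of length at most $n$ that start at $0$ and are otherwise disjoint. Call these paths legs. Any two legs form a path.

Let $l\ge1$ be the least integer such that the $l$-th step of each leg, if it exists, is good in both two-leg paths containing it. Cut the legs at these steps. By (11), each of the three outer parts has $J\le4$ with everything else.

For each $j<l$, the $j$-th step of some leg is covered by a loop of a two-leg path. This loop cannot cover an $l$-th step, so it lies in the central part. If $l\ge2$, one of the three truncated two-leg paths therefore has at least $(l-1)/3$ bad steps. Its length is at most $2(l-1)$, so it is irregular.

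Let $E_l$ be the event that a vacant irregular path with length in $[(l-1)/3,2l]$ starts in $B_l(0)$, and let $E_1$ be the sure event. Three applications of Lemma 2 bound the expected number of triples by
$$e^{12}(1+2d\,b_n)^3\sum_{l\ge1}\mathbb E\big[|B_l(0)|^3;E_l\big].$$
By (8), (9), Lemma 6 and Proposition 5, the $l$-th summand is at most $C_dl^{41-K}$. ∎

## 6. Gluing two clusters

**Proposition 9.** *Suppose that $u>u_*$ and $H(\infty)$ holds.*

- (i) *If $1\le n<\infty$, $b_n\ge2s$ and $n'=2n+202$, then $b_{n'}/n'\ge d^{1-a}(b_n/n)^2$.*
- (ii) *If $\chi(u)\ge2s$, then $\displaystyle\liminf_{\varepsilon\downarrow0}\frac{\chi(u)-\chi(u+\varepsilon)}{\varepsilon}\ge c_d\,\chi(u)^2$.*

*Proof.* Let $n\le\infty$ with $b_n\ge2s$. Put $b=1+b_n$, which is finite by (1).

### Two distant exits from a cube

Let $\sigma=\{0,1\}^{200}\times\{0\}^{d-200}$, so that $|\sigma|=s$. For $z\notin\sigma$, let $\mathcal C_z$ be the cluster of $z$ in $\mathcal V\setminus\sigma$. Let $X_z$ be the number of its vertices within distance $n$ of $z$, measured in that cluster.

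Cutting paths at their last visit to $\sigma$ gives $b_n\le s+\sum_z\mathbb EX_z$, where $z$ runs over the at most $2ds$ outer neighbours of $\sigma$. So one such neighbour satisfies
$$\mathbb E^\sigma X_z\ge\mathbb EX_z\ge d^{-2}b.\tag{18}$$
Let $z'$ be the reflection of $z$ through the centre of $\sigma$. It also satisfies (18), and $|z-z'|_1\ge200$. A path of length $202$ joins $z$ to $z'$ through $\sigma$.

### The weighted clusters barely interact

Put $h(x)=\mathbb E^\sigma[X_z;\,x\in\mathcal C_z]$, and define $h'$ likewise from $z'$. Sum over the length $l$ of a path from $z$ to $x$ that avoids $\sigma$, and apply (7) and Lemma 6. For short paths use (4), and for long paths use $\mathbb P^\sigma\le d^{2s}\mathbb P$. This gives
$$h(x)\le d^{10}b\,f(x-z),\qquad h'(x)\le d^{10}b\,f(x-z'),\tag{19}$$
where $f=f_1+f_2$ and
$$f_1=\sum_{0\le l\le d^{1/10}}(l+1)^9d^{l/10}D^{*l},\qquad f_2=d^{2s}\sum_{l>d^{1/10}}(l+1)^9t_l.$$
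Since $\|D^{*l}\|_{4/3}\le(l/d)^{l/4}$, we have $\|f_1\|_{4/3}\le2$. By (16), $\|f_2\|_{4/3}\le d^{-40}$ for $K$ large.

A walk needs at least 200 steps to go from $z$ to $z'$. Hence $D^{*(l+l')}*g(z'-z)=D^{*m}*g(z'-z)$ with $m=\max(l+l',200)$. By (2),
$$f_1*g*f_1(z'-z)\le C\sum_{200\le m\le2d^{1/10}}(m+1)^{20}\big(d^{1/10}\sqrt{m/d}\big)^m\le d^{-40}.$$
By Young's inequality, the terms involving $f_2$ contribute at most $2\|g\|_2\|f\|_{4/3}\|f_2\|_{4/3}$. Therefore
$$f*g*f(z'-z)\le d^{-39}.\tag{20}$$

### A coupling

Under $\mathbb P^\sigma$, let $\mathcal T$ be the union of the trajectories that visit a neighbour of $\mathcal C_z$. Removing a trajectory can only increase $X_z$ and $\mathcal C_z$. The Mecke formula [LP] and the inequality $D*g\le g$ give
$$\mathbb E^\sigma[X_z;\,y\in\mathcal T]\le\sum_xh(x)\sum_{x'\sim x}v(x'-y)\le2d\,(h*v)(y).$$
Since $v(0)\ge1$, it follows that $\mathbb E^\sigma[X_z;\,y\in\mathcal C_z\cup\mathcal T]\le3d\,(h*v)(y)$.

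Condition on a nonempty finite value of $\mathcal C_z$ and on the trajectories that visit its boundary. The remaining trajectories form the Poisson process restricted to those avoiding $\sigma$, $\mathcal C_z$ and its boundary. We may take them to be the corresponding trajectories of an independent sample from $\mathbb P^\sigma$.

Let $\mathcal V'$, $\mathcal C'$ and $X'$ be the values of $\mathcal V$, $\mathcal C_{z'}$ and $X_{z'}$ in that sample. They are independent of $(\mathcal C_z,\mathcal T)$, and $\mathcal V\supset\mathcal V'\setminus\mathcal T$ whenever $\mathcal C_z\neq\emptyset$.

Let $G=\{\mathcal C'\cap(\mathcal C_z\cup\mathcal T)=\emptyset\}$. By (18)–(20),
$$\mathbb E[X_zX';G]\ge d^{-4}b^2-3d\sum_y(h*v)(y)h'(y)\ge(d^{-4}-6u\,d^{-18})b^2\ge\tfrac12d^{-4}b^2.\tag{21}$$
On $G\cap\{X_zX'>0\}$, the set $\mathcal C'$ is vacant and lies in a cluster of $\mathcal V\setminus\sigma$ different from $\mathcal C_z$.

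For connected vertices $x,y$, let $\Pi(x,y)$ be the set of $w$ such that every vacant path from $x$ to $y$ meets $w+\sigma$. For other pairs, let it be empty. Then $\Pi(x,y)\subset\gamma-\sigma$ for every vacant path $\gamma$ from $x$ to $y$. On $G$, each pair $(x,y)$ counted by $X_zX'$ satisfies $0\in\Pi(x,y)$ and $y\in B_{2n+202}(x)$.

### Proof of (i)

By (21), (4) and translation invariance,
$$\tfrac12p^sd^{-4}b^2\le\sum_{x,y}\mathbb P\big(0\in\Pi(x,y),\,y\in B_{n'}(x)\big)=\sum_y\mathbb E\big[|\Pi(0,y)|;\,y\in B_{n'}(0)\big]\le s(n'+1)b_{n'}.$$
Since $p^s\ge d^{-2s}$ and $a=2s+6$, this proves (i) for large $d$.

### Proof of (ii)

Take $n=\infty$. Let $Z$ be the sum of $g$ over $(\mathcal C_z\cup\sigma\cup\mathcal C')-\sigma$. By Lemma 6, (19) and $\|g\|_2\le C$, we have $\mathbb E[X_zX'Z]\le C_db^2$. So there is $T=T(d)$ such that
$$\mathbb E[X_zX';\,G,\,Z\le T]\ge\tfrac14d^{-4}b^2.$$
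Define
$$\Pi'(x,y)=\Big\{w\in\Pi(x,y):\sum_{w'\in\Pi(x,y)}g(w-w')\le T\Big\}.$$
On $G\cap\{Z\le T\}$, each pair counted by $X_zX'$ has $0\in\Pi'(x,y)$. As in (i), we obtain $\sum_y\mathbb E|\Pi'(0,y)|\ge c_d\chi^2$.

The equilibrium measure of $\Pi'$ satisfies $g*e_{\Pi'}=1$ on $\Pi'$. Summing over $\Pi'$ gives $|\Pi'|\le T\,\mathrm{cap}(\Pi')\le T\,\mathrm{cap}(\Pi)$.

Level $u+\varepsilon$ is obtained by adding independent trajectories with intensity $\varepsilon\nu$. A new trajectory that first enters $\Pi(0,y)$ at $w$ continues as a simple random walk. With probability at least $(2d)^{-s}$ it covers $w+\sigma$, and so disconnects $0$ from $y$. Thus
$$\chi(u)-\chi(u+\varepsilon)\ge\sum_y\mathbb E\Big[1-\exp\big(-\varepsilon(2d)^{-s}\,\mathrm{cap}(\Pi(0,y))\big)\Big].$$
Divide by $\varepsilon$ and apply Fatou's lemma. ∎

## 7. Proof of Theorem 1

**The bootstrap.** Put $N_0=\lfloor d^{1/10}\rfloor+1$. If $2dp\le1-d^{-1/20}$, then (4) gives
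$$b_{N_0}\le ep\sum_{i\ge0}(2dp)^i\le\frac{N_0}{400d}\le1.$$
Lemma 7 then gives $A(u)\le1$ and $\chi(u)<\infty$. This applies at $u_1$ and slightly below it, so $A(u_1)\le1$ and $u_*<u_1$.

Let $\bar u=\max(u_0,u_*)$. Each $b_n$ is continuous in $u$. By (1) and the bound $b_n/n\le\chi/n$, the function $A$ is continuous on $(\bar u,u_1]$, and its defining supremum is attained there.

Suppose that $d^{a-1}<A(u)\le d^a$ for some $u$ in this interval. Proposition 9(i), applied at a maximizing $n$, gives $A\ge d^{1-a}A^2$, a contradiction. By continuity, $A\le d^{a-1}$ on $(\bar u,u_1]$. Passing to the limit in each $b_n$, we conclude that
$$b_n(u)\le d^{a-1}n\qquad\text{for all }n\ge1\text{ and }u\in[\bar u,u_1].\tag{22}$$

**The location of $u_*$.** Put $m=N_0$. Let $x$ have $m$ coordinates equal to $\pm1$ and all others zero. Let $Y$ count the vacant paths among the $m!$ shortest paths from $0$ to $x$. Given one of these paths, at most $m^{2i}$ of them have exactly $i$ vertices outside it. By (4),
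$$\mathbb EY\ge m!\,p^{m+1},\qquad \mathbb EY^2\le e\,m!\,p^{m+1}\sum_{i\ge0}(m^2p)^i\le2e\,m!\,p^{m+1}.$$
Use $\mathbb P(Y>0)\ge(\mathbb EY)^2/\mathbb EY^2$ and sum over the $2^m\binom dm$ choices of $x$. This gives $b_m\ge p(2dp)^m/11$.

By (22), $2dp\le1+o(1)$ at $\bar u$. At $u_0$ we have $2dp\ge d^{0.05}$, so $\bar u=u_*>u_0$. The first paragraph of this section shows that $2dp\ge1-d^{-1/20}$ at $u_*$. Since $g(0)=1+O(1/d)$, it follows that $u_*=\log(2d)+o(1)$.

**The triangle condition.** By (22), $H(\infty)$ holds at $u_*$. Since $\tau_{u_*}\le\sum_{n\ge0}t_n$, the bound (16) gives $\tau_{u_*}\in\ell^{4/3}\subset\ell^2$. Young's inequality proves (d).

**Ball growth and susceptibility.** Suppose that $b_N(u_*)<N/(400d)$ for some $N\ge N_0$. By (22) and continuity, the hypotheses of Lemma 7 would hold at some $u<u_*$. This would give $\chi(u)<\infty$, which is impossible. Hence $b_n(u_*)\asymp n$.

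A path of length at most $n$ that is vacant at level $u_*$ remains vacant at level $u_*+\varepsilon$ with probability at least $e^{-\varepsilon(n+1)}$. Taking $n=\lceil1/\varepsilon\rceil$ gives $\chi(u_*+\varepsilon)\ge c_d/\varepsilon$ for $\varepsilon\le1$.

In particular, Proposition 9(ii) applies on an interval immediately to the right of $u_*$. There the increasing function $1/\chi$ has derivative at least $c_d$ almost everywhere. Thus $1/\chi(u)\ge c_d(u-u_*)$, which proves (b).

**Absence of percolation at $u_*$.** We use a change of measure in the manner of [Ne, Hu]. Explore $\mathcal C$ one vertex at a time. At each step, reveal the trajectories through the queried vertex that have not yet been revealed. Stop when the cluster is exhausted or $n$ of its vertices have been found. There are at most $1+2d|\mathcal C|$ steps.

Given the past, each step reveals a Poisson process whose intensity is the level times a measure of mass at most one. For $1\le u<u'$, the relative entropy of its law at level $u'$ with respect to its law at level $u$ is at most
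$$u'\log(u'/u)-u'+u\le(u'-u)^2.$$
By the chain rule, the relative entropy of the whole exploration is at most $(u'-u)^2(1+2d\chi(u'))$. Relative entropy dominates squared Hellinger distance. With Markov's inequality at level $u'$, this gives
$$\sqrt{\mathbb P_u(|\mathcal C|\ge n)}\le\sqrt{\chi(u')/n}+(u'-u)\sqrt{1+2d\chi(u')}.$$
Take $u=u_*-\varepsilon$ and $u'=u_*+\varepsilon$, with $\varepsilon$ small. By (b),
$$\mathbb P_{u_*}(|\mathcal C|\ge n)\le\mathbb P_{u_*-\varepsilon}(|\mathcal C|\ge n)\le C_d\Big(\frac1{\varepsilon n}+\varepsilon\Big).$$
Letting $n\to\infty$ proves (a). Choosing $\varepsilon=n^{-1/2}$ proves the upper tail bound in (c).

**The lower tail bound.** Work at $u_*$ and write $V_n=|B_n(0)|$. We have $\mathbb EV_n\ge c_dn$, and Lemma 8 gives $\mathbb EV_n^2\le C_dn^3$. The upper tail bound gives
$$\mathbb E[V_n;\,V_n\le\kappa n^2]\le\mathbb E\min(|\mathcal C|,\kappa n^2)\le C_d\sqrt\kappa\,n.$$
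Choose $\kappa=\kappa(d)>0$ so that this is at most half of $\mathbb EV_n$. Cauchy–Schwarz then yields
$$\mathbb P(|\mathcal C|>\kappa n^2)\ge\frac{(\mathbb EV_n)^2}{4\,\mathbb EV_n^2}\ge\frac{c_d}n.$$
This completes the proof of (c) and of Theorem 1. ∎

## References

- [AN] M. Aizenman, C. M. Newman, *Tree graph inequalities and critical behavior in percolation models*, J. Stat. Phys. 36 (1984).
- [BA] D. J. Barsky, M. Aizenman, *Percolation critical exponents under the triangle condition*, Ann. Probab. 19 (1991).
- [Be] W. Beckner, *Inequalities in Fourier analysis*, Ann. of Math. 102 (1975).
- [BK] J. van den Berg, H. Kesten, *Inequalities with applications to percolation and reliability*, J. Appl. Probab. 22 (1985).
- [BR] A. Blanc-Renaudie, *Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$*, arXiv:2610.10502.
- [CC] M. Charalambides, M. Christ, *Near-extremizers of Young's inequality for discrete groups*, arXiv preprint (2011).
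- [DGRST] H. Duminil-Copin, S. Goswami, P.-F. Rodriguez, F. Severo, A. Teixeira, *Phase transition for the vacant set of random walk and random interlacements*, arXiv preprint (2023), with two companion papers.
- [DMPS] H. Duminil-Copin, A. Markar, R. Panis, G. Slade, *A random walk approach to high-dimensional critical phenomena*, arXiv:2605.21438.
- [GRS] S. Goswami, P.-F. Rodriguez, Y. Shulzhenko, *Strong local uniqueness for the vacant set of random interlacements*, arXiv preprint (2025).
- [HS] T. Hara, G. Slade, *Mean-field critical behaviour for percolation in high dimensions*, Comm. Math. Phys. 128 (1990).
- [Hu] T. Hutchcroft, *On the derivation of mean-field percolation critical exponents from the triangle condition*, J. Stat. Phys. 189 (2022).
- [KNa] G. Kozma, A. Nachmias, *The Alexander–Orbach conjecture holds in high dimensions*, Invent. Math. 178 (2009).
- [KNi] G. Kozma, S. Nitzan, *A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality*, arXiv:2401.12397.
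- [LP] G. Last, M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press (2017).
- [Ne] C. M. Newman, *Some critical exponent inequalities for percolation*, J. Stat. Phys. 45 (1986).
- [SS] V. Sidoravicius, A.-S. Sznitman, *Percolation for the vacant set of random interlacements*, Comm. Pure Appl. Math. 62 (2009).
- [Sz1] A.-S. Sznitman, *Vacant set of random interlacements and percolation*, Ann. of Math. 171 (2010).
- [Sz2] A.-S. Sznitman, *On the critical parameter of interlacement percolation in high dimension*, Ann. Probab. 39 (2011).
- [T] A. Teixeira, *On the uniqueness of the infinite cluster of the vacant set of random interlacements*, Ann. Appl. Probab. 19 (2009).
- [W] D. Windisch, *Random walk on a discrete torus and random interlacements*, Electron. Commun. Probab. 13 (2008).
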